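\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\allowdisplaybreaks

\begin{document}
\title[The Hyperboloidal Penrose Inequality and Rigidity]{The Sharp Spacetime Penrose Inequality in the Asymptotically Hyperboloidal Regime, and the Case of Equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Penrose inequality with its optimal constant for asymptotically hyperboloidal initial data satisfying the dominant energy condition, in every dimension $n\geq3$ and for every decay rate $\tau>n/2$. If $n\leq7$, the horizon may have both future and past components. In dimension three we also settle the case of equality, for hyperboloidal and for asymptotically flat ends: for any outermost apparent horizon, equality forces the data to be a slice of the Schwarzschild spacetime. The inequality is deduced by gluing from the recent asymptotically flat theorem of OpenAI, and rigidity comes from a causal Killing field produced by duality. A consequence is Wang's conjecture for asymptotically hyperbolic $3$-manifolds, including its rigidity statement.
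\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Penrose \cite{Penrose} argued that if weak cosmic censorship holds, then the mass of an isolated system is at least that of a Schwarzschild black hole with the same horizon area. To express this in terms of initial data, let $(M,g,k)$ be a smooth initial data set of dimension $n\geq3$, with energy and momentum densities normalized by
\begin{equation}
2\mu=R_g+(\Tr_gk)^2-|k|_g^2,\qquad J=\dv_g\big(k-(\Tr_gk)g\big).
\end{equation}
The \emph{dominant energy condition} (DEC) is $\mu\geq|J|_g$. Throughout, $M$ is an \emph{exterior}: it is connected, orientable and complete, with nonempty compact boundary and a single end. The end carries coordinates $x=ry$, where $y$ lies on the unit sphere $(S^{n-1},\sigma)$ of area $\omega$, and $S_r$ denotes a coordinate sphere.

The data are \emph{asymptotically flat} (AF) if $\mu,J\in L^1$ and
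\begin{equation}
g-\delta=O_l(r^{-q}),\qquad k=O_{l-1}(r^{-1-q}),\qquad \tfrac{n-2}{2}<q<n-2,
\end{equation}
with $l=2$ for $n=3,4$ and $l=6$ otherwise. The ADM energy and momentum are
\[
E=\lim_{r\to\infty}\int_{S_r}\frac{(g_{ij,i}-g_{ii,j})\nu^j}{2(n-1)\omega},\qquad
P_i=\lim_{r\to\infty}\int_{S_r}\frac{(k_{ij}-(\Tr_gk)g_{ij})\nu^j}{(n-1)\omega}.
\]

A hypersurface $\Sigma$ whose unit normal $\nu$ points towards the end has null expansions $\theta_\pm=H\pm\Tr_\Sigma k$. It is a MOTS if $\theta_+=0$ and a MITS if $\theta_-=0$. We call $\partial M$ \emph{trapped} if each component satisfies $\theta_+\leq0$ or $\theta_-\leq0$, and \emph{of pure type} if one of these holds on all components. A \emph{cut} is the compact boundary of a closed, connected, smooth domain containing the end; portions lying in $\partial M$ are included. The infimum of the areas of cuts is the \emph{minimal enclosing area} $\A$. It is positive, since every cut crosses each fibre of a fixed thin tube from $\partial M$ to infinity. Finally, $\partial M$ is an \emph{outermost apparent horizon} if it is the one and only cut all of whose components are MOTS or MITS.

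The Penrose conjecture \cite{Mars} asserts that under the DEC
\begin{equation}\label{e:PI}
E>|P|\quad\text{and}\quad m:=\sqrt{E^2-|P|^2}\geq\frac12\Big(\frac{\A}{\omega}\Big)^{\frac{n-2}{n-1}},
\end{equation}
with equality only for slices of the Schwarzschild spacetime. For $n=3$ the inequality reads $m\geq\sqrt{\A/16\pi}$. The case $k=0$ is due to Huisken-Ilmanen \cite{HI}, Bray \cite{Bray} and Bray-Lee \cite{BrayLee}. For general $k$ and $n=3$, Allen-Bryden-Kazaras-Khuri \cite{ABKK} proved $m\geq\sqrt{\A/\mathcal{C}}$ with $\mathcal{C}<10^{18}$, for at least one outermost apparent horizon, whose components may be of both types. Sharp results for special classes of data appear in \cite{BDKS,Dong}. The sharp constant for future trapped boundaries was recently obtained in a preprint of OpenAI. Our main results all depend on this theorem, of which only the statement is used.

\begin{theorem}[{\cite[Theorems 1.3, 1.5 and Corollary 1.4]{OAI}}]\label{t:OAI}
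Inequality \eqref{e:PI} holds for every AF exterior satisfying the DEC with $\theta_+\leq0$ on $\partial M$.
\end{theorem}

Equality for AF data is studied in \cite{OAIrig} under additional hypotheses on the horizon. The next result assumes only that the horizon is outermost. It may be disconnected, may have components of both types, and need not be known to minimize area.

\begin{theorem}\label{t:flat}
Let $(M,g,k)$ be an AF exterior satisfying the DEC, with trapped boundary.
\begin{enumerate}
\item If $n\leq7$ or the boundary is of pure type, then \eqref{e:PI} holds.
\item If $n=3$, $\partial M$ is an outermost apparent horizon, and equality holds, then $\partial M$ is a round sphere of area $16\pi m^2$, and the interior of $M$ embeds isometrically with second fundamental form $k$ into the Schwarzschild exterior spacetime of mass $m$.
\end{enumerate}
\end{theorem}

We do not regard part (1) as new, since the charged inequality of \cite{OAIch} allows both trapping signs when $n\geq4$. It is needed below, and we derive it directly from Theorem \ref{t:OAI}.

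Our main concern is with slices that reach null infinity. Let $b=(1+r^2)^{-1}dr^2+r^2\sigma$ be the hyperbolic metric, and let $C^{l,\alpha}_\tau$ consist of the tensors $T$ for which $r^\tau T$ is uniformly $C^{l,\alpha}$ on unit $b$-balls of the end. The data are \emph{asymptotically hyperboloidal} (AH) if
\begin{equation}\label{e:AH}
e:=g-b\in C^{2,\alpha}_\tau,\qquad \eta:=k-g\in C^{1,\alpha}_\tau,\qquad r\mu,\,rJ\in L^1,\qquad \tfrac n2<\tau<n.
\end{equation}
This is the standard range in which the energy-momentum is defined \cite{DS,Michel}. With all operations taken with respect to $b$, put
\begin{equation}\label{e:mass}
\mathcal{M}(V)=\lim_{r\to\infty}\int_{S_r}\frac{\big(V(\dv e-d\Tr e)+\Tr(e+2\eta)dV-(e+2\eta)(\nabla V,\cdot)\big)(\nu)}{2(n-1)\omega}.
\end{equation}
Then $E=\mathcal{M}(\sqrt{1+r^2})$ and $P_i=\mathcal{M}(x^i)$.

For $n=3$ and Wang asymptotics, \cite{ABKK} gives $E\geq\sqrt{\A/\mathcal{C}}$. The best result known to us is \cite{OAIbondi}. It proves \eqref{e:PI} for $n=3$, future trapped boundary and timelike $(E,P)$, assuming the third order expansion at infinity of Cha-Khuri-Sakovich \cite{CKS}, and it does not classify the case of equality. Here we treat all dimensions and all decay rates, and prove rigidity.

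\begin{theorem}\label{t:hyp}
Both parts of Theorem \ref{t:flat} hold for AH exteriors.
\end{theorem}

The constant is optimal, as equality is attained by $k=g$ and
\begin{equation}\label{e:kottler}
g=\frac{dr^2}{1+r^2-2mr^{2-n}}+r^2\sigma,\qquad r^{n-2}\geq2m.
\end{equation}
Thus both main theorems of \cite{ABKK} hold with $\mathcal{C}=16\pi$, with the mass in place of the energy, for every outermost apparent horizon, and with the conjectured case of equality. Taking $k=g$ yields a conjecture of Wang \cite{Wang}, which Neves \cite{Neves} showed to be inaccessible to the usual inverse mean curvature flow argument. For the asymptotics of \cite{CKS}, the inequality in it can also be obtained from \cite{OAIbondi} by a time reversal. The rigidity statement appears to be new in any asymptotic class.

\begin{corollary}\label{c:wang}
Let $(M,g)$ be a $3$-dimensional exterior with $R_g\geq-6$, such that $(M,g,g)$ satisfies \eqref{e:AH} with $\tau>2$. If $\partial M$ is the one and only cut with $H=2$, then $m\geq\sqrt{|\partial M|/16\pi}$. Equality holds if and only if $(M,g)$ is isometric to \eqref{e:kottler}.
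\end{corollary}

\begin{remark}
We do not prove rigidity for $n>3$. The restriction $n\leq7$ for mixed boundaries comes only from the regularity of MITS in Section \ref{s:past}. The reduction of the AH inequality to the AF one is valid in all dimensions.
\end{remark}

The paper is organized as follows. Section \ref{s:glue} contains a perturbation lemma and a gluing lemma. These are used in Section \ref{s:past} to trade past trapped boundary components for future trapped ones, and in Section \ref{s:end} to trade a hyperboloidal end for a flat one. In Section \ref{s:killing} we show that equality produces a causal Killing field. In Section \ref{s:main} this field is shown to be static, and Reiris' classification \cite{Reiris} completes the proof. The passage from a variational argument, through a causal solution of the adjoint equations, to static uniqueness is also the scheme of \cite{OAIrig}, and its first stages follow the study of mass minimizers by Huang-Lee \cite{HL}.

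\section{Deformation and Gluing of Initial Data}\label{s:glue}

This section provides the two tools used in all later constructions. Fix $a\in(0,1)$ with $a<q$ in the AF case and $a<2\tau-n$ in the AH case. Let $\rho$ be a smooth positive function equal to $r^{-n-a}$ in the end.

\subsection{Strict inequalities}
For bounded functions $u,\psi$ consider
\begin{equation}\label{e:conf}
g_t=e^{2tu}g,\qquad k_t=e^{tu}k+t\psi g_t.
\end{equation}
The conformal transformation laws give
\begin{equation}\label{e:conf2}
\begin{split}
e^{2tu}\mu_t&=\mu+(n-1)t(-\Delta u+\psi\Tr k)+O(t^2),\\
e^{tu}J_t&=J+(n-1)t\big(k(\nabla u,\cdot)-d\psi\big)+O(t^2),\\
e^{tu}\theta_{\pm,t}&=\theta_\pm+(n-1)t(\partial_\nu u\pm e^{tu}\psi).
\end{split}
\end{equation}
The remainders are bounded by $Ct^2(|\nabla u|^2+\psi^2+|u\psi|+|u\,d\psi|)$. Put
\[
\mathcal{I}(u,\psi)=-\Delta u+\psi\Tr k-|k(\nabla u,\cdot)-d\psi|.
\]
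The following is proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:strict}
On any AF or AH exterior there are smooth $u,\psi$ with $\mathcal{I}(u,\psi)\geq\rho$, with $\psi=0$ near $\partial M$, and with $\partial_\nu u<0$ on $\partial M$. In the AF case $\psi=0$ and $u=C(r^{2-n}-r^{2-n-a})$ near infinity. In the AH case both functions are radial near infinity and equal $Cr^{-n}+O(r^{-n-a})$, with the same constant $C$ and with corresponding estimates for all derivatives.
\end{lemma}

For this pair and small $t>0$, the data \eqref{e:conf} stay in the same asymptotic class, $(E,P)$ changes by $O(t)$, and
\begin{equation}\label{e:strict}
e^{2tu}(\mu_t-|J_t|_{g_t})\geq\mu-|J|_g+t\rho,\qquad e^{tu}\theta_{\pm,t}<\theta_\pm\quad\text{on }\partial M.
\end{equation}

\subsection{Gluing}
Suppose that $g=\ell^2ds^2+\gamma_s$, and let $\nu=\ell^{-1}\partial_s$. Decompose $k$ into $p=k(\nu,\nu)$, the $1$-form $X=k(\nu,\cdot)^\top$, and the tangential part $k^\top$. Let $\chi_\pm=(2\ell)^{-1}\partial_s\gamma_s\pm k^\top$, and for a $1$-form $W$ on a level set put $Q(W)=\frac12R_\gamma+\dv W-|W|^2$. The Gauss and Codazzi equations read
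\begin{equation}\label{e:foli}
\begin{split}
\mu\pm J(\nu)&=Q(\pm X-d\log\ell)-\nu(\theta_\pm)\pm p\theta_\pm-\tfrac12|\chi_\pm|^2-\tfrac12\theta_+\theta_-,\\
J^\top&=\ell^{-1}\big(\partial_sX-d(\ell p)\big)+HX+\dv k^\top-d\Tr k^\top+k^\top(\nabla\log\ell,\cdot),
\end{split}
\end{equation}
where $d$, $\nabla$ and $\dv$ act along the level sets. The DEC is strict exactly when $(\mu+J(\nu),\mu-J(\nu),J^\top)$ lies in the open convex cone
\[
\mathcal{K}=\{(a_+,a_-,W):a_\pm>0,\ a_+a_->|W|^2\}.
\]
The \emph{Bartnik data} of a hypersurface are $\B=(\gamma,\theta_+,\theta_-,X)$, and their \emph{boost} by a function $\beta$ is $\B^\beta=(\gamma,e^\beta\theta_+,e^{-\beta}\theta_-,X+d\beta)$. Write $\B_0\succ\B_1$ if the metrics agree and the difference of the other three entries lies in $\mathcal{K}$. This relation is preserved by a common boost. The hypothesis of the next lemma is the strict form of the crease condition of Kazaras-Khuri-Lin \cite{KKL}; for related smoothing results see \cite{JW,Miao}.

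\begin{lemma}\label{l:glue}
Let $M_0,M_1$ carry initial data satisfying the DEC. Let $\Sigma$ be a closed hypersurface lying in the boundary of both, with normal pointing out of $M_0$ and into $M_1$. Suppose that the DEC is strict along $\Sigma$ on both sides, and that $\B_0\succ\B_1^\beta$ for some smooth $\beta$. Then $M_0\cup(\Sigma\times[0,1])\cup M_1$ carries smooth data satisfying the DEC, equal to the given data outside a small neighborhood of the collar, such that the map collapsing the collar onto $\Sigma$ has Lipschitz constant arbitrarily close to $1$.
\end{lemma}

\begin{proof}
Let $\B(s)=(\gamma,\vartheta_+(s),\vartheta_-(s),W(s))$ be affine in $s$, with $\B(-1)=\B_0^{-\beta}$ and $\B(2)=\B_1$. For $s\in[0,1]$ let $\theta_\pm(s)$ and $X(s)$ be the entries of $\B(s)^{(1-s)\beta}$, and set $H=\frac12(\theta_++\theta_-)$. Define data on the collar by this $X$ together with
\[
\ell=\varepsilon,\quad \gamma_s=\exp\Big(\frac{-2\varepsilon}{n-1}\int_s^1H\Big)\gamma,\quad k^\top=\frac{\theta_+-\theta_-}{2(n-1)}\gamma_s,\quad p=-\frac\beta\varepsilon.
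\]
The level sets have null expansions $\theta_\pm(s)$, and \eqref{e:foli} gives
\[
\varepsilon(\mu\pm J(\nu))=-e^{\pm(1-s)\beta}\vartheta_\pm'+O(\varepsilon),\qquad \varepsilon J^\top=W'+O(\varepsilon).
\]
The DEC is therefore strict for small $\varepsilon$. Perturb $g$ on $M_0$ near $\Sigma$, by $O(\varepsilon)$ in $C^2$, so that it induces $\gamma_0$. Since $\B_0\succ\B(0)^\beta$ and $\B(1)\succ\B_1$, both ends of the collar now satisfy the hypothesis with zero boost. Lemma \ref{l:corner} smooths these two corners with an arbitrarily small $C^0$ change of the metric.
\end{proof}

\section{Past Trapped Boundary Components}\label{s:past}

Here we show that a cylinder may be attached behind a stable MITS, without loss of enclosing area, so that both expansions vanish on the new boundary. This is an initial data version of the stationary null hypersurface of Engelhardt-Wall \cite{EW}, with an eigenfunction as lapse in the manner of Mantoulidis-Schoen \cite{MS}. Other collars ending on horizons are constructed in \cite{EKM}.

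We use the following existence theorem \cite{AM,Eichmair}, \cite[Theorems 3.3 and 4.6]{AEM}. Let $n\leq7$, and consider a compact connected region whose boundary is split into two nonempty parts. Suppose that $\theta_-<0$ on the first part with respect to the inward normal, and $\theta_->0$ on the second with respect to the outward normal. Then the interior contains a smooth closed MITS which bounds a region together with the first part. It is stable, meaning that the variation of $\theta_-$ in some direction $\phi_-\nu$ with $\phi_->0$ is nonnegative.

\begin{proposition}\label{p:past}
Let $n\leq7$, and let $(M,g,k)$ be an AF exterior satisfying the DEC with trapped boundary. For each $\varepsilon>0$ there is an AF exterior satisfying the DEC, with $\theta_+\leq0$ on its boundary, such that $|(E',P')-(E,P)|<\varepsilon$ and $\A'\geq(1-\varepsilon)\A$.
\end{proposition}

\begin{proof}
By \eqref{e:strict} we may assume that the DEC is strict and that $\partial M=\Sigma_+\sqcup\Sigma_-$ with $\theta_\pm<0$ on $\Sigma_\pm$. We may also assume $\Sigma_-\neq\emptyset$. With respect to $-\nu$, the past expansion of $\Sigma_+$ is $-\theta_+>0$. Hence $\Sigma_+$ together with a large sphere is an outer barrier, and there is a stable MITS separating them from $\Sigma_-$. Let $M_1$ be the exterior that remains outside it. Its enclosing area is at least $\A$, and each of its boundary components lies in $\Sigma_+$ or is a stable MITS $\Sigma$.

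Let $(\gamma,\theta_+,0,X)$ be the Bartnik data of such a $\Sigma$. By stability, the strict DEC and \eqref{e:foli}, we have $Q(-X-d\log\phi_-)>0$. The operators
\[
L_\pm\phi=-\Delta\phi\pm2\langle X,\nabla\phi\rangle+(\tfrac12R_\gamma\pm\dv X-|X|^2)\phi
\]
are adjoint to one another, and $L_\pm\phi=\phi\,Q(\pm X-d\log\phi)$ for $\phi>0$. Let $\phi_+>0$ be a principal eigenfunction of $L_+$ (see \cite{AMS}). Pairing with $\phi_-$ shows that its eigenvalue is positive, so $Q(X-d\log\phi_+)>0$. Set
\[
\ell=\sqrt{\phi_+\phi_-},\qquad \beta_0=\tfrac12\log(\phi_-/\phi_+),\qquad X_0=X+d\beta_0.
\]
Then $\pm X_0-d\log\ell=\pm X-d\log\phi_\pm$. On $\Sigma\times[0,1]$ consider
\[
g_0=\ell^2ds^2+e^{2\delta(s^2-1)}\gamma,\qquad k_0=\ell(ds\otimes X_0+X_0\otimes ds).
\]
When $\delta=0$, \eqref{e:foli} gives $\mu\pm J(\nu)>0$ and $J^\top=0$. So the DEC is strict for small $\delta>0$. Both expansions equal $2(n-1)\delta s/\ell$; they vanish at $s=0$ and are positive at $s=1$. For a large constant $c$, the Bartnik data at $s=1$ thus dominate
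\[
(\gamma,\theta_+,0,X)^{\beta_0-c}=(\gamma,e^{\beta_0-c}\theta_+,0,X_0).
\]
Attach this cylinder to each such $\Sigma$ using Lemma \ref{l:glue}.

The projection $\Pi$ of the new exterior $M'$ onto $M_1$ has Lipschitz constant as close to $1$ as we wish. If $\partial D$ is a cut of $M'$, then $\partial(D\cap M_1)\subset\Pi(\partial D)$, because every fibre of the attached region ends on $\partial M'$. After rounding corners, this gives the bound on $\A'$.
\end{proof}

Together with Theorem \ref{t:OAI}, and the time reversal $k\mapsto-k$ for boundaries of pure past type, this proves Theorem \ref{t:flat}(1).

\section{Replacing a Hyperboloidal End}\label{s:end}

In this section an AH end is replaced by an AF end of nearly the same mass. We first improve the asymptotics. The argument is a linear version of the density theorem of Dahl-Sakovich \cite{DS}, arranged so that the boundary plays no role. Write $r=\sinh s$.

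\begin{lemma}\label{l:density}
Let $(M,g,k)$ be AH and satisfy the DEC. It may be approximated by AH data satisfying the strict DEC, so that the metrics converge uniformly, $(E,P)$ converges, and any inequality $\theta_\pm\leq0$ on a boundary component is preserved. Near infinity the approximating data have the form
\begin{equation}\label{e:nice}
\begin{gathered}
g=(1+2\varphi)b,\qquad \varphi=\varphi_0r^{-n}+o_2(r^{-n}),\\
\Tr_{S_r}\eta=\eta_0r^{-n}+o(r^{-n}),\qquad |\eta(\nu,\cdot)|=O(r^{-n}),
\end{gathered}
\end{equation}
with $\varphi_0,\eta_0\in C^\infty(S^{n-1})$ and norms taken with respect to $b$.
\end{lemma}

\begin{proof}
Choose $\tau'<\tau$ with $2\tau'>n+a$. In the end write $w=(e,\eta)$ and $(\mu,J)=\mathcal{L}w+\mathcal{Q}(w)$, where $\mathcal{L}$ is the linearization at the hyperboloid and $\mathcal{Q}$ is at least quadratic. If $\mathring\eta$ is trace free, then
\[
\mathcal{L}(2\varphi b,\mathring\eta)=\big((n-1)(-\Delta\varphi+n\varphi),\ \dv\mathring\eta\big).
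\]
We take $\mathring\eta$ to be the trace free part of $\mathcal{L}_Wb$ for a vector field $W$. On $\mathbb{H}^n$, both $-\Delta+n$ and $W\mapsto\dv\mathring\eta$ are isomorphisms $C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ for $-1<\delta<n$ \cite[Theorem C and Proposition G]{Lee}.

Let $\zeta_R=\zeta(r/R)$ equal $1$ for $r\leq R$ and $0$ for $r\geq2R$. The source $f_R=\zeta_R\mathcal{L}w-\mathcal{L}(\zeta_Rw)$ is smooth, is compactly supported, and tends to $0$ in $C^{0,\alpha}_{\tau'}$. Solve $\mathcal{L}v_R=f_R$ with $v_R=(2\varphi b,\mathring\eta)$. For a fixed large $r_0$ set
\[
w_R=\zeta_Rw+(1-\zeta_{r_0})v_R.
\]
The resulting data are unchanged for $r\leq r_0$, and $w_R\to w$ in $C^{2,\alpha}_{\tau'}\times C^{1,\alpha}_{\tau'}$. Consequently
\[
(\mu_R,J_R)=\zeta_R(\mu,J)+o(1)r^{-2\tau'},\qquad \mu_R-|J_R|_{g_R}\geq-o(1)\rho.
\]
The numerator in \eqref{e:mass} is a $1$-form whose divergence is twice the pairing of $\mathcal{L}w$ with $(V,-\nabla V)$. This pairing is integrable, and $\mathcal{L}w_R=\zeta_R\mathcal{L}w$ for $r\geq2r_0$. Hence $(E_R,P_R)\to(E,P)$.

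Now fix $R$. The two operators commute with rotations, so $\varphi$, $\mathring\eta$ and all their rotational derivatives are $O(r^{-\delta})$ for every $\delta<n$, together with their covariant derivatives. For $r\geq2R$, in a parallel frame along radial geodesics, the equations then give
\[
\varphi_{ss}+(n-1)\varphi_s-n\varphi=O(r^{-\delta-2}),\qquad (\partial_s+n)\mathring\eta(\partial_s,\cdot)=O(r^{-\delta-1}).
\]
The same holds after rotational differentiation, and integration yields \eqref{e:nice}.

Finally, apply \eqref{e:conf} with the pair $(u,\psi)$ provided by Lemma \ref{l:strict} for $(g,k)$. Replacing $(g,k)$ by $(g_R,k_R)$ changes $\mathcal{I}(u,\psi)$ by $o(1)\rho$, so \eqref{e:strict} holds uniformly in $R$. Taking $t=t_R\to0$ slowly makes the DEC strict and preserves the form \eqref{e:nice}.
\end{proof}

The new end is quasi-spherical in the sense of Bartnik \cite{Bartnik}. A heat flow for the mass aspect is also used in \cite{OAIbondi}. Here Lemma \ref{l:glue} takes the place of the bending performed there, so that only linearized equations need to be solved.

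\begin{proposition}\label{p:end}
Let $(M,g,k)$ be AH and satisfy the DEC. For each $\varepsilon>0$ there is an AF exterior satisfying the DEC, with the same trapping inequalities on its boundary, such that $|(E',P')-(E,-P)|<\varepsilon$ and $\A'\geq(1-\varepsilon)\A$.
\end{proposition}

\begin{proof}
We may assume the conclusions of Lemma \ref{l:density}. With $\mathbf{M}=2(n^2-1)\varphi_0+2\eta_0$, formula \eqref{e:mass} becomes
\[
(E,P)=\frac1{2(n-1)\omega}\int_{S^{n-1}}(1,y)\mathbf{M}.
\]
On $S_R$, where $R=\sinh s$, we have
\[
\theta_+=(n-1)\frac{e^s}{R}+O(R^{-n}),\qquad \theta_-=(n-1)\frac{e^{-s}}{R}-\frac{\mathbf{M}}{2R^n}+o(R^{-n}).
\]
Rescale the data to $(R^{-2}g,R^{-1}k)$, boost by the constant $-s$, and put $\epsilon=R^{2-n}$. The Bartnik data of $S_R$ become
\begin{equation}\label{e:BR}
\gamma_R=\sigma+o(\epsilon),\quad \theta_+=n-1+o(\epsilon),\quad \theta_-=n-1-\epsilon\mathbf{M}+o(\epsilon),\quad X=o(\epsilon),
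\end{equation}
with the first error measured in $C^2(\sigma)$ and the others in $C^0(\sigma)$.

Fix $\delta>0$, and on a new copy of $[1,\infty)\times S^{n-1}$ solve the heat equation
\[
(n-1)r\partial_rv-\Delta_\sigma v=\frac\delta r,\qquad v|_{r=1}=\frac{\mathbf{M}/2+\delta}{n-1}.
\]
Then $v=E+\frac{2\delta}{n-1}+O(r^{-1})$, with corresponding estimates for all derivatives. The tensor $\pi=-\frac12\mathbf{M}r^{1-n}dr^2$ is divergence free for the Euclidean metric $g_{E}=dr^2+r^2\sigma$. With $\zeta$ as before, define
\[
g_1=(1+\epsilon r^{2-n}v)^2dr^2+r^2\big(\sigma+\zeta(r)(\gamma_R-\sigma)\big),\qquad k_1=\epsilon\Big(\pi-\frac{\Tr_{g_E}\pi}{n-1}g_E\Big).
\]
By \eqref{e:foli}, the part of $\mu_1$ that is linear in $v$ equals $\epsilon r^{-n}((n-1)r\partial_rv-\Delta_\sigma v)$. The quadratic terms in the constraints are $O(\epsilon^2r^{2-2n})$, and $2n-2\geq n+1$. Therefore
\[
\mu_1=(\epsilon\delta+o(\epsilon))r^{-n-1},\qquad |J_1|=o(\epsilon)r^{-n-1},
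\]
and the DEC is strict for large $R$. At $r=1$ the induced metric is $\gamma_R$, and up to $o(\epsilon)$
\[
\theta_+=n-1-\epsilon\delta,\qquad \theta_-=n-1-\epsilon(\mathbf{M}+\delta),\qquad X=0.
\]
These data are dominated by \eqref{e:BR}, so Lemma \ref{l:glue} attaches the new end to the region inside $S_R$. After scaling back, the ADM energy-momentum is $(E+\frac{2\delta}{n-1},-P)$.

The map $\Pi$ collapsing the collar and the new end radially onto $S_R$ is $(1+o(1))$-Lipschitz. Given a cut $\partial D$ of the new exterior, take the part of $D$ inside $S_R$ together with everything outside $S_R$ in $M$. The boundary of this region lies in $\Pi(\partial D)$, since a ray starting outside $D$ must cross $\partial D$. Hence $\A\leq(1+o(1))\A'$.
\end{proof}

Applying Theorem \ref{t:flat}(1) to these exteriors and letting $\varepsilon\to0$ proves the first part of Theorem \ref{t:hyp}.

\section{A Causal Killing Field}\label{s:killing}

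From now on $n=3$, the data are AF or AH and satisfy the DEC, $\partial M$ is an outermost apparent horizon, and $\A=16\pi m^2$. In the AH case we lower $\tau$ so that $\tau<2$. The aim of this section is to place the data in a stationary spacetime.

\begin{proposition}\label{p:killing}
We have $|\partial M|=\A$. Moreover, there are a function $N$ and a vector field $Y$, smooth up to the boundary, such that $\lambda:=N^2-|Y|^2\geq0$ and the following hold.
\begin{enumerate}
\item In the interior $N>0$. The metric $\mathbf{g}=-N^2dt^2+g(dx+Ydt,dx+Ydt)$ induces $(g,k)$ on $\{t=0\}$. With $\xi=\partial_t$, it satisfies $\mathbf{Ric}=\mu N^{-2}\xi^\flat\otimes\xi^\flat$ and $\mu\lambda=0$.
\item On each component of $\partial M$, either $N>0$, $Y=\pm N\nu$ and $\partial_\nu\lambda>0$, or else $N=0$, $\partial_\nu N>0$, $Y=0$ and $\nabla Y=0$.
\item In the AF case $(N,Y)=(E,-P)/m+O(r^{-q})$. In the AH case $N$ is comparable to $r$, and $|Y^\flat\wedge dN|=O(r^{2-\tau})$.
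\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: variation of the enclosing area.}
Regard $\partial M$ as an obstacle, and let $\mathcal{S}$ be the set of enclosures of least perimeter. Large spheres are strictly mean convex, so these minimizers lie in a fixed compact set, and $\mathcal{S}$ is nonempty and compact under $L^1$ convergence of the enclosed regions. Each $S\in\mathcal{S}$ has area $\A$, is of class $C^{1,1}$, and is smooth and minimal away from $\partial M$ \cite[Theorem 1.3]{HI}. Two minimizers are tangent wherever they meet, since the union of the enclosed regions is again a minimizer.

For a variation $z=(\dot g,\dot k)$ put $a_S(z)=\frac12\int_S\Tr_S\dot g$. By Reshetnyak's continuity theorem this is continuous on $\mathcal{S}$. Minimizers for $g+t\dot g$ subconverge to an element of $\mathcal{S}$, with convergence of areas, so the same theorem gives
\begin{equation}\label{e:danskin}
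\A(g+t\dot g)\geq\A+t\min_{\mathcal{S}}a_S(z)-o(t)\qquad\text{as }t\downarrow0.
\end{equation}

\emph{Step 2: duality.}
Write $\Phi=(\mu,J)$. Following \cite{CH}, let $Dz=(\dot\mu,\dot J-\frac12\dot g(J,\cdot))$, which is the derivative of $\Phi$ in a $g_t$-orthonormal frame. Assign a type to each boundary component, and let $\dot\theta$ be the variation of the corresponding vanishing expansion.

Let $\mathcal{V}$ be spanned by the smooth variations with compact support, which may meet $\partial M$, and by the following variations, cut off so as to be supported in the end. Here $f\in C^\infty(S^2)$ is arbitrary.
\begin{itemize}
\item In the AH case, the derivatives of \eqref{e:conf} with $u=\psi=fr^{-3}$.
\item In the AF case, the derivative of \eqref{e:conf} with $u=r^{-1}$ and $\psi=0$, and the variations $(0,\pi-\frac12(\Tr_\delta\pi)\delta)$ with $\pi=fr^{-2}dr^2$.
\end{itemize}
All of these satisfy $Dz=o(\rho)$.

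Consider triples $(F,\vartheta,h)$, where $F=(F_0,F_1)$ is a continuous section of $\mathbb{R}\oplus T^*M$ with $F=o(\rho)$, $\vartheta\in C(\partial M)$, and $h\in C(\mathcal{S})$. Define the sublinear functionals
\[
\mathbf{e}=\max\big\{0,\ \sup\rho^{-1}(|F_1|-F_0),\ \sup\vartheta\big\},\qquad \mathbf{p}=C\mathbf{e}-\min h.
\]
Let $\kappa=1/(4m)$. We claim that if $C$ is large, then $\mathbf{p}\geq0$ on the subspace of triples
\begin{equation}\label{e:triples}
\big(Dz+c\Phi,\ \dot\theta,\ \kappa a_S(z)-8\pi\dot m\big),\qquad z\in\mathcal{V},\quad c\in C_c(M).
\end{equation}
Indeed, let $z_*$ be the variation given by Lemma \ref{l:strict}. Take $\varepsilon>\mathbf{e}$ and $z'=z+C_1\varepsilon z_*$, with $C_1$ a large fixed constant. By \eqref{e:conf2} we have $\dot\theta(z')<0$, and there is a bounded function $c'$ such that $F'=Dz'+c'\Phi$ satisfies $F_0'-|F_1'|\geq\varepsilon\rho$. In an orthonormal frame the constraints of $(g,k)+tz'$ equal $(1-tc')\Phi+tF'+O(t^2\rho)$. For small $t>0$ these data therefore satisfy the DEC and have trapped boundary, so \eqref{e:PI} applies to them. With \eqref{e:danskin} this gives $\kappa\min a_S(z')\leq8\pi\dot m(z')$, and the claim follows on letting $\varepsilon\downarrow\mathbf{e}$.

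By the Hahn-Banach theorem, some linear functional dominated by $\mathbf{p}$ vanishes on \eqref{e:triples}. The Riesz theorem represents it by Radon measures $N\geq|Y|$ on $M$, a measure $w\geq0$ on $\partial M$, and a probability measure $\varpi$ on $\mathcal{S}$. Thus $N\mu+J(Y)=0$, and for all $z\in\mathcal{V}$
\begin{equation}\label{e:first}
8\pi\dot m-\kappa\int_{\mathcal{S}}a_S(z)\,d\varpi=\int_M(N,Y)\cdot Dz-\int_{\partial M}w\,\dot\theta.
\end{equation}

\emph{Step 3: $\varpi$ is concentrated on $\partial M$.}
Let $\phi$ be smooth with compact support in the interior. Choose a metric $-dt^2+g+2tk+t^2(\cdot)$ whose Einstein tensor $G$ has spatial part $J\otimes J/(\mu+\varepsilon)$ at $t=0$, and let $\mathbf{n}=\partial_t$. Let $z$ be the variation of the induced data under the displacement $\phi\mathbf{n}$. Then $a_S(z)=\int_S\phi\Tr_Sk$.

Write $Y=\upsilon N$ with $|\upsilon|\leq1$, and put $\mathbf{l}=\mathbf{n}+\upsilon$. Differentiating $G(\mathbf{n},\mathbf{l})$ and using the Bianchi identity gives
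\begin{equation}\label{e:bianchi}
(1,\upsilon)\cdot Dz=\phi\sum_{i=1}^3(\nabla_{e_i}G)(e_i,\mathbf{l})+G(\nabla\phi,\mathbf{l})+G\big(\mathbf{n},\nabla\phi+\upsilon(\phi)\mathbf{n}\big),
\end{equation}
where the $e_i$ are an orthonormal frame of $M$. Since $|J|\leq\mu$, this expression is bounded uniformly in $\varepsilon$. It vanishes where $\mu=0$, because $\Phi$ vanishes to second order there.

Where $\mu>0$, the tensor $G$ converges with its tangential derivatives to $\mathcal{J}\otimes\mathcal{J}/\mu$ as $\varepsilon\to0$, where $\mathcal{J}=G(\mathbf{n},\cdot)$. At $N$-almost every such point, the relation $N\mu+J(Y)=0$ shows that $\mathbf{l}$ is null and $\mathcal{J}=-\mu\mathbf{l}^\flat$. The nonpositive function $|\mathcal{J}|^2$ then has a maximum there, so $(\nabla_{e_i}\mathcal{J})(\mathbf{l})=0$. Hence all three terms of \eqref{e:bianchi} tend to zero.

By dominated convergence in \eqref{e:first}, $\int_{\mathcal{S}}\int_S\phi\Tr_Sk\,d\varpi=0$ for all $\phi$. As minimizers are tangent where they meet, $\Tr_Sk$ depends only on the point and not on $S$. It follows that for $\varpi$-almost every $S$ we have $\Tr_Sk=0$, and so $\theta_\pm=0$, on $S\setminus\partial M$.

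Near a point where such an $S$ touches a MOTS component of $\partial M$, it is a $C^{1,1}$ graph solving $\theta_+=0$ almost everywhere. By the strong maximum principle it contains that component. The same holds for MITS components. Thus $S$ is a smooth cut consisting of MOTS and MITS, and so $S=\partial M$. In particular $|\partial M|=\A$ and $H\geq0$ on $\partial M$.

\emph{Step 4: the interior equations.}
Varying $k$ and then $g$ in the interior, \eqref{e:first} yields in the sense of distributions
\begin{equation}\label{e:KID}
\mathcal{L}_Yg=-2Nk,\qquad \nabla^2N=N*(\mathrm{Ric}+k*k)+Y*\nabla k+k*\nabla Y,
\end{equation}
where $*$ stands for a linear combination of contractions. The divergence of the first equation and the trace of the second form an elliptic system, so $N$ and $Y$ have smooth densities in the interior. We denote these by the same letters. Differentiating the first equation expresses $\nabla^2Y$ through curvature, $Y$ and $\nabla(Nk)$. Hence $\Xi=(N,dN,Y,dY^\flat)$ is parallel for a connection that is smooth up to $\partial M$, and it extends smoothly to the boundary.

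\emph{Step 5: the boundary conditions.}
Variations with $\dot k=0$ and $\dot g$ vanishing to second order on $\partial M$ leave no boundary terms in \eqref{e:first}, while $\dot\mu|_{\partial M}$ is arbitrary. So the measures $N$ and $Y$ do not charge $\partial M$. Let $\Sigma$ be a component on which $\theta_\pm=0$ is the assigned condition. Varying $k$ near $\Sigma$ and integrating by parts gives
\[
\int_\Sigma\big(\langle Y,\nu\rangle\Tr_\Sigma\dot k-\dot k(Y^\top,\nu)\mp w\Tr_\Sigma\dot k\big)=0,
\]
so $Y=\pm w\nu$. The variation \eqref{e:conf} with $\psi=0$ gives
\[
\int_\Sigma\Big((N-w)\partial_\nu u-u\big(\partial_\nu N+k(Y,\nu)-\kappa\big)\Big)=0.
\]
Therefore on $\Sigma$
\begin{equation}\label{e:bc}
Y=\pm N\nu,\qquad \partial_\nu N+k(Y,\nu)=\kappa,\qquad \partial_\nu\lambda=2\kappa N,
\end{equation}
where the last identity follows from the first two and \eqref{e:KID}.

Along $\Sigma$, equations \eqref{e:KID} and \eqref{e:bc} bound $|\nabla Y|$ by $C(N+|\nabla^\Sigma N|)$. The tangential trace of the Hessian equation then gives
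\[
\Delta_\Sigma N\leq-\kappa H+C(N+|\nabla^\Sigma N|).
\]
As $H\geq0$, either $N>0$ or $N\equiv0$ on $\Sigma$. This proves (2).

If $N$ vanished at an interior point, then $N\geq|Y|$ would force $\Xi=0$ there, and hence everywhere, contrary to \eqref{e:bc}. So $\mathbf{g}$ is defined over the interior, and by \eqref{e:KID} it induces $(g,k)$. Up to a divergence, $\int(N\mu+J(Y))$ is the Einstein-Hilbert action of $\mathbf{g}$ per unit time, and it is stationary with respect to $k$. Its variation in $g$ is thus $-\frac12\int N\langle G,\dot g\rangle$, where $G$ now denotes the Einstein tensor of $\mathbf{g}$. By \eqref{e:first} this variation also equals $\frac12\int\dot g(J,Y)$. The relation $N\mu+J(Y)=0$ implies $J=-\mu Y^\flat/N$ and $\mu\lambda=0$. Hence $G=\mu N^{-2}\xi^\flat\otimes\xi^\flat$, which is trace free, and (1) follows.

\emph{Step 6: asymptotics.}
In the AF case, $\mathbf{x}=(N,Y)$ satisfies
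\[
|\partial^2\mathbf{x}|\leq Cr^{-1-q}|\partial\mathbf{x}|+Cr^{-2-q}|\mathbf{x}|.
\]
As in \cite{BC}, Gronwall's inequality shows that $\partial\mathbf{x}$ is bounded, and then that it tends to a constant at the rate $r^{-q}$. The constant vanishes because $N\geq|Y|$. Substituting back twice gives $\mathbf{x}=(N_\infty,Y_\infty)+O_1(r^{-q})$. For the variations in $\mathcal{V}$ supported in the end, integration by parts turns \eqref{e:first} into $\dot m=N_\infty\dot E+Y_\infty\cdot\dot P$. Since $(\dot E,\dot P)$ is arbitrary, $(N_\infty,Y_\infty)=(E,-P)/m$.

In the AH case, use a $b$-parallel frame along radial geodesics, with primes denoting $\partial_s$. Then $\Xi'=(\mathbb{A}+O(r^{-\tau}))\Xi$ for a constant matrix $\mathbb{A}$. The solutions of the unperturbed system come from Killing fields of Minkowski space and are $O(e^s)$, so Gronwall's inequality gives $\Xi=O(r)$. Let the subscript $T$ denote components tangent to $S_r$, and let $N_T=(dN)_T$. Up to errors $O(r^{1-\tau})$, the system contains the first order forms of
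\[
N''=N,\qquad N_T'=0,\qquad Y_s'=-N,\qquad Y_T''=Y_T+N_T.
\]
Since $1<\tau<2$, there are continuous $N_+(y)$ and $Y_+(y)$ for which
\begin{gather*}
N,\,N'=N_+r+O(r^{1-\tau}),\qquad N_T=O(1),\qquad Y_s=-N'+O(1),\\
Y_T=Y_+r-N_T+O(r^{1-\tau}).
\end{gather*}
The inequality $|Y|\leq N$ forces $Y_+=0$. Thus $Y^\flat+dN=O(1)\,ds+O(r^{1-\tau})$, and $Y^\flat\wedge dN=O(r^{2-\tau})$. Finally, for $u=\psi=fr^{-3}$ we have $8\pi(\dot E,\dot P)=8\int(1,y)f$, while the right side of \eqref{e:first} equals
\[
\lim_{r\to\infty}2\int_{S_r}(u\,\partial_sN-N\partial_su)=8\int_{S^2}fN_+.
\]
Hence $N_+=(E-P\cdot y)/m>0$, which completes (3).
\end{proof}

\section{Proof of the Main Theorems}\label{s:main}

It remains to show that $\mathbf{g}$ is the Schwarzschild metric. The difficulty is that $\xi$ might be null at interior points. Let $Z$ be the interior zero set of $\lambda$, which by Proposition \ref{p:killing}(2) stays away from $\partial M$. Let $\mathsf{d}$ be the distance to $Z\cup\partial M$. On $U=\{\lambda>0\}$ the spacetime is vacuum, and
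\begin{equation}\label{e:quot}
\mathbf{g}=-\lambda(dt-A)^2+\overline g,\qquad A=\lambda^{-1}Y^\flat,\qquad \overline g=g+\lambda^{-1}Y^\flat\otimes Y^\flat.
\end{equation}
The inverse $\overline g^{-1}=g^{-1}-N^{-2}Y\otimes Y$ extends smoothly across $Z$, where its kernel is spanned by $Y^\flat$.

\begin{lemma}\label{l:null}
On compact subsets of $M$, we have $|Y^\flat\wedge d\mathsf{d}|\leq C\mathsf{d}$ almost everywhere in $U$. No curve in $U$ of finite $\overline g$-length converges to a point of $Z$.
\end{lemma}

\begin{proof}
Near $\partial M$ the estimate follows from \eqref{e:bc}. In the interior, $\mathbf{Ric}(\xi,\xi)=0$ gives $\Box\lambda=-2|\nabla\xi|^2_{\mathbf{g}}$. Split the $2$-form $\nabla\xi^\flat$ into its normal part $\mathsf{E}$ and tangential part $\mathsf{B}$, so that $|\nabla\xi|^2_{\mathbf{g}}=|\mathsf{B}|^2-2|\mathsf{E}|^2$. Contracting with $\xi$ shows that $|N\mathsf{E}+i_Y\mathsf{B}|=\frac12|d\lambda|$. Also $2|i_Y\mathsf{B}|^2\leq N^2|\mathsf{B}|^2$. Hence, locally,
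\begin{equation}\label{e:hopf}
\Box\lambda\leq C|d\lambda|.
\end{equation}
On functions independent of $t$, the operator $\Box$ has the nonnegative principal symbol $\overline g^{-1}$.

Suppose that a small ball in $U$ touches $Z$ at $x_0$, with normal not parallel to $Y(x_0)$. We apply Hopf's argument. Shrink the ball so that $x_0$ is the only point of contact. Let $\varrho$ be the distance from its center and $\varrho_0$ its radius. For large $L$, the function $\phi=e^{-L\varrho^2}-e^{-L\varrho_0^2}$ satisfies $\Box\phi>C|d\phi|$ on a small ball $B$ about $x_0$. For small $\varepsilon$, the function $\lambda-\varepsilon\phi$ is positive on $\partial B$ and vanishes at $x_0$. At an interior minimum we find $\Box\lambda\geq\varepsilon\Box\phi>C|d\lambda|$, which contradicts \eqref{e:hopf}.

Shortest geodesics therefore meet $Z$ parallel to $Y$, and the estimate follows. Since $\lambda\leq C\mathsf{d}^2$ near $Z$, we obtain there
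\[
|d\mathsf{d}|^2_{\overline g}=N^{-2}\big(\lambda+|Y^\flat\wedge d\mathsf{d}|^2\big)\leq C\mathsf{d}^2.
\]
So $\log\mathsf{d}$ is locally Lipschitz for $\overline g$, which proves the last assertion.
\end{proof}

The next argument is the classical integral identity for staticity, with cutoffs adapted to $Y$. In the AH case the boundary term at infinity vanishes precisely because $\tau>3/2$.

\begin{lemma}\label{l:static}
The form $A$ is closed on $U$.
\end{lemma}

\begin{proof}
The mixed components of the vacuum equations for \eqref{e:quot} state that $\dv_{\overline g}(\lambda^{3/2}dA)=0$. Test this with $\chi^2A'$, where $dA'=dA$ and $\chi$ is Lipschitz with compact support in $U$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{e:cacc}
\int\chi^2\lambda^{3/2}|dA|^2_{\overline g}\,dV_{\overline g}\leq4\int\lambda^{3/2}|A'\wedge d\chi|^2_{\overline g}\,dV_{\overline g}.
\end{equation}
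We have $dV_{\overline g}=N\lambda^{-1/2}dV_g$ and $|Y^\flat\wedge d\chi|_{\overline g}^2=\lambda N^{-2}|Y^\flat\wedge d\chi|_g^2$. So wherever $A'=A$, the integrand on the right is $N^{-1}|Y^\flat\wedge d\chi|_g^2\,dV_g$.

In the AH case take $A'=A$ and $\chi=(1-\zeta(\mathsf{d}/\varepsilon))\zeta(N/R)$, with $\zeta$ as in Section \ref{s:end}. By Lemma \ref{l:null} and Proposition \ref{p:killing}(2), the derivative of the first factor contributes a uniformly bounded integrand, on a set whose volume tends to zero with $\varepsilon$. By Proposition \ref{p:killing}(3), the derivative of the second factor contributes an integrand $O(R^{1-2\tau})$ on a set of volume $O(R^2)$. Let $\varepsilon\to0$ and then $R\to\infty$.

In the AF case $\lambda\to1$, and $A$ differs from a constant $1$-form by $O(r^{-q})$. Subtracting an exact form supported far out, we obtain $A'=O(r^{-q})$. Use $\zeta(r/R)$ as the second factor. Its contribution to \eqref{e:cacc} is $O(R^{1-2q})$, which tends to zero.
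\end{proof}

We now appeal to the classification of Reiris \cite{Reiris}. Let $(\overline M,\overline g)$ be a connected, orientable, metrically complete $3$-manifold with nonempty compact boundary. Let $v$ be positive in the interior and zero on the boundary, with $v\,\mathrm{Ric}=\nabla^2v$ and $\Delta v=0$. Then the solution is a Schwarzschild exterior, a Boost, or of Myers/Korotkin-Nicolai type. In the last two cases $\overline M$ has a single end, diffeomorphic to $T^2\times[1,\infty)$, on which the solution is asymptotic to a Kasner solution. In all three cases $v$ has a limit in $[0,\infty]$ at infinity.

\begin{proof}[Proof of Theorems \ref{t:flat} and \ref{t:hyp}]
The inequalities were proved in Sections \ref{s:past} and \ref{s:end}, so assume that equality holds under the hypotheses of part (2). By Lemma \ref{l:static}, $(\overline g,v)$ with $v=\sqrt\lambda$ solves the static vacuum equations on $U$.

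We check that this solution is regular at a component $\Sigma$ of $\partial M$. If $N=0$ on $\Sigma$, then Proposition \ref{p:killing}(2) shows that $v$ and $Y/v$ are smooth, with $Y/v=0$ on $\Sigma$. If $N>0$, then $\lambda$ is a defining function, and $Y^\flat=\phi\,d\lambda+\lambda W$ with $\phi\neq0$ and $W$ smooth. Thus $\overline g=g+(2\phi\,dv+vW)^2$, which is smooth and positive definite when $v$ replaces $\lambda$ as the normal coordinate. In both cases $\overline g$ and $g$ induce the same metric on $\Sigma$.

Let $\overline M$ be a component of $U$ adjacent to $\partial M$, together with the adjacent boundary components. It is complete, by Lemma \ref{l:null} and the inequality $\overline g\geq g$. Reiris' theorem therefore applies, and the limit of $v$ at infinity is positive by the maximum principle. A sequence in $\overline M$ converging to a point of $Z$ would diverge in $\overline M$ while $v\to0$, so no such sequence exists. Hence the interior of $\overline M$ is both open and closed in the interior of $M$, and the two coincide.

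The end of $M$ is not toroidal, so $(\overline M,\overline g,v)$ is a Schwarzschild exterior. Its boundary is a round sphere of area $|\partial M|=16\pi m^2$, so its mass is $m$. Since $M$ is now simply connected, $A=df$. By \eqref{e:quot}, $\mathbf{g}=-v^2dT^2+\overline g$ with $T=t-f$, and the graph $T=-f$ is the required embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wang}]
Take $k=g$, so that the DEC holds and $\partial M$ is a MITS. Since $\tau>2$, large spheres have $H>2$. As in the proof of \cite[Corollary 1.4]{ABKK}, minimize area minus twice the enclosed volume, outside any cut with $H\leq2$ and inside a large sphere. This produces a smooth cut with $H=2$, which must be $\partial M$. It follows that $\partial M$ is an outermost apparent horizon and that $\A=|\partial M|$. Theorem \ref{t:hyp} gives the inequality, and in the case of equality it realizes $M$ as a slice of the Schwarzschild spacetime with $k=g$.

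Let $\mathbf{n}$ be the unit normal of this slice, and let $e_1\perp\mathbf{n}$ be a unit vector tangent to a sphere of symmetry. By the Codazzi equation, $\mathbf{n}$ is an eigenvector of the Jacobi operator of $e_1$. On $e_1^\perp$ this operator has eigenvalue $-m/r^3$ on the $(T,r)$-plane and $2m/r^3$ in the remaining direction. So $\mathbf{n}$ lies in the $(T,r)$-plane, and the slice is spherically symmetric. The conditions $R_g=-6$, and $H=2$ at $r=2m$, then give \eqref{e:kottler}. Conversely, \eqref{e:kottler} attains equality.
\end{proof}

\appendix
\section{Companion to Section \ref{s:glue}}\label{s:app}

Two elementary constructions were postponed in Section \ref{s:glue}.

\begin{proof}[Proof of Lemma \ref{l:strict}]
We first find $u_1$ with $-\Delta u_1>|k||\nabla u_1|$ on $M$ and $\partial_\nu u_1<0$ on $\partial M$, where $|k|$ is the operator norm. Let $\phi=r^{2-n}-r^{2-n-a}$ in the AF case and $\phi=r^{-1/2}$ in the AH case. For $r\geq r_1$ with $r_1$ large, $\phi$ is decreasing and satisfies the differential inequality. In the AF case it does so with a margin comparable to $\rho$.

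Inside $S_{3r_1}$ solve $\Delta v=-1$, with $\partial_\nu v=-1$ on $\partial M$ and $v=0$ on $S_{3r_1}$. For $L>\sup|k|^2$, the function $\phi(2r_1)-\varepsilon e^{-Lv}$ satisfies both requirements. For small $\varepsilon$ it is less than $\phi$ on $S_{r_1}$ and greater than $\phi$ on $S_{3r_1}$. A smooth, concave, nondecreasing regularization of the minimum of the two functions preserves the inequality, and this defines $u_1$. In the AF case a multiple of $u_1$ proves the lemma.

In the AH case put
\[
h=\frac{(r/R)^a}{1+(r/R)^a},\qquad u_2=(1-h)^{n/a},\qquad \psi_2=hu_2.
\]
With primes denoting $r\partial_r$, we have $u_2'=-n\psi_2$ and
\[
\psi_2'-u_2'=(n+a)h(1-h)u_2,\qquad -u_2''-(n-1)u_2'+n\psi_2=n(\psi_2'-u_2').
\]
Therefore
\[
\mathcal{I}(u_2,\psi_2)=(n-1)(n+a)h(1-h)u_2+O(r^{-\min(\tau,2)})hu_2.
\]
As $(1-h)^{-1}\leq2r^a$, this exceeds $h(1-h)u_2$ for $r\geq r_0$, where $r_0$ does not depend on $R\geq1$. Cut off $u_2-1$ and $\psi_2$ on $r_0\leq r\leq2r_0$ so that they vanish inside. This creates an error $O(R^{-a})$. Now add $R^{-a/2}\zeta(r/R)u_1$ to $u_2$, and note that $\mathcal{I}$ is superadditive. For large $R$ the new term dominates the error on $r\leq2r_0$. Its own cutoff error on $R\leq r\leq2R$ tends to zero, while $h(1-h)u_2$ is bounded below there. A multiple of the resulting pair has all the stated properties.
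\end{proof}

\begin{lemma}\label{l:corner}
If $\beta=0$ in Lemma \ref{l:glue}, then the data on $M_0\cup_\Sigma M_1$ can be smoothed in a small neighborhood of $\Sigma$, preserving the DEC, with an arbitrarily small $C^0$ change of the metric.
\end{lemma}

\begin{proof}
Use Gaussian coordinates on each side, and extend both sets of data $(ds^2+\gamma^i_s,k^i)$ smoothly across $s=0$. Write $\gamma_s^1-\gamma_s^0=sB_s$. Let $\phi$ be smooth, with $\phi=0$ for $s\leq-1$, $\phi=s$ for $s\geq1$, and $\phi''>0$ on $(-1,1)$. Put $h(s)=\phi'(s/\delta)$ and
\[
\gamma_s=\gamma^0_s+\delta\phi(s/\delta)B_s,\qquad k=k^0+h(k^1-k^0).
\]
These data are smooth and equal the given data for $|s|\geq\delta$, and the metric has changed by $O(\delta)$. For $|s|\leq\delta$, equation \eqref{e:foli} gives
\[
(\mu\pm J(\nu),J^\top)=h'\big[(\theta^0_\pm-\theta^1_\pm,X^1-X^0)+O(\delta)\big]+\mathcal{F}(h)+O(\delta).
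\]
Here $\mathcal{F}$ is continuous on $[0,1]\times\Sigma$ and independent of $\delta$. Its values $\mathcal{F}(0)$ and $\mathcal{F}(1)$ are the constraints of the two sides along $\Sigma$, which lie in $\mathcal{K}$. The bracket also lies in $\mathcal{K}$, uniformly for small $\delta$. Where $h$ is close to $0$ or $1$, the sum is therefore in $\mathcal{K}$. Elsewhere $h'\geq c/\delta$, and the first term dominates.
\end{proof}

\end{document}
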